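\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Periodic quintic Schr\"odinger equation in $L^2$]
{Global solutions of the mass-critical Schr\"odinger equation on the circle with large initial data in $L^2$}
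\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global, mass-conserving solutions of
$$
i\partial_t u+\partial_x^2u=\gamma|u|^4u,\qquad u(0)=\phi\in L^2(\T),
$$
for every $\phi$ in the defocusing case $\gamma=1$, and for every $\phi$ below the ground state mass in the focusing case $\gamma=-1$. The solutions are continuous in $L^2$ and are strong limits of smooth solutions. We also prove a periodic counterpart of Dodson's space-time bound: for $p<6$, the integral of $|u|^p$ over $I\times\T$ is at most $C(1+|I|/(6-p))$, where $C$ depends only on the mass.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the quintic Schr\"odinger equation on the circle $\T=\R/2\pi\Z$,
\begin{equation}\label{NLS}
\left\{\begin{array}{ll}
i\partial_tu+\partial_x^2u=\gamma|u|^4u, & (t,x)\in\R\times\T,\\
u(0,x)=\phi(x), & x\in\T,
\end{array}\right.
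\end{equation}
where $\gamma\in\{-1,1\}$. The mass $\|u(t)\|_{L^2}^2$ is conserved, and $L^2$ is the scaling-critical space. We call a number $M>0$ \emph{admissible} if $\gamma=1$, or if $\gamma=-1$ and $M<\sqrt3\,\pi/2$. The latter number is the mass of the ground state on the line. Smooth data of admissible mass have global smooth solutions, by conservation of energy.

On the line, Dodson \cite{D1,D2} proved that every $L^2$ datum of admissible mass has a global solution, whose $L^6_{t,x}$ norm is bounded in terms of the mass. On the circle, Bourgain \cite{B} proved local well-posedness in $H^s$ for $s>0$, using the estimate
\begin{equation}\label{Bourgain}
\|e^{it\partial_x^2}P_{\le N}\phi\|_{L^6([0,1]\times\T)}\le C_N\|\phi\|_{L^2},\qquad C_N\lesssim_\epsilon N^\epsilon .
\end{equation}
He also showed that $C_N\gtrsim(\log N)^{1/6}$. This loss left the case $s=0$ open. Kishimoto \cite{K} showed that it rules out a smooth solution map on $L^2(\T)$, so the problem cannot be solved by iteration.

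There has been rapid progress for $s>0$. Herr--Kwak \cite{HK1,HK2} proved global well-posedness in $H^s$, $s>0$, for the analogous cubic equation on $\T^2$, first for small and then for large mass. After the polylogarithmic bound of Guth--Maldague--Wang \cite{GMW}, the sharp bound $C_N\lesssim(\log N)^{1/6}$ was obtained by Deng--Fan--Guo--Guo--Luo \cite{DFGGL}, together with a weak-type $L^6$ estimate, and by Li--Yung \cite{LY}. For global results on \eqref{NLS} below $H^1$, see \cite{D3,Mc,SY} and the references there. Most recently, Xu--Yang--Zhang \cite{XYZ} proved global well-posedness of \eqref{NLS} in $H^s$ for every $s>0$ and every admissible mass.

All these results on the nonlinear equation use positive regularity to absorb the logarithm in \eqref{Bourgain}. Our first theorem gives global existence at $s=0$, in the same range of masses as on the line.

\begin{thm}\label{main1}
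Let $M$ be admissible, and let $\phi\in L^2(\T)$ satisfy $\|\phi\|_{L^2}^2\le M$. Then \eqref{NLS} has a global distributional solution
$$
u\in C(\R;L^2(\T))\cap\bigcap_{p<6}L^p_{\rm loc}(\R\times\T)\qquad\mbox{with}\qquad\|u(t)\|_{L^2}=\|\phi\|_{L^2}.
$$
Moreover, let $\phi_n$ be any smooth data of mass at most $M$ that converge to $\phi$ in $L^2$. Then a subsequence of the corresponding solutions converges to such a solution in $C([-T,T];L^2(\T))$ for every $T>0$.
\end{thm}

The proof rests on a space-time bound that depends on the mass alone.

\begin{thm}\label{main2}
Let $M$ be admissible. There is $C_M$ such that every smooth solution of \eqref{NLS} with mass at most $M$ satisfies
\begin{equation}\label{main-bound}
\int_I\int_\T|u|^p\,dx\,dt\le C_M\Big(1+\frac{|I|}{6-p}\Big)
\end{equation}
for every interval $I$ and every $2\le p<6$. The same bound holds for the solutions constructed in Theorem \ref{main1}.
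\end{thm}

\begin{rem}
We do not prove uniqueness or continuous dependence in $L^2(\T)$. Thus Theorem \ref{main1} settles the existence part of the global well-posedness problem. In the focusing case, solutions may blow up once the ground state mass is reached \cite{OT}.
\end{rem}

No perturbation theory is available in $L^2(\T)$, so the proofs use a priori estimates only. In Section \ref{sec_local}, we sort the Fourier coefficients of a solution by size. The small coefficients may change arbitrarily fast, but they change slowly compared with their number, and this is enough for a space-time estimate. In Section \ref{sec_bound}, we show that the large coefficients matter only through bubbles that solve the equation on the line. This gives Theorem \ref{main2}. In Section \ref{sec_sep}, we show that frequencies $N$ and $N^{1+\epsilon}$ interact at a rate of about $1/\epsilon$, in place of $\log N$. In Section \ref{sec_global}, we average the mass flux over many frequency cutoffs and deduce that no mass escapes to infinite frequency. This gives Theorem \ref{main1}.

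Several ideas come from earlier work. Logarithmically short time intervals, and the reduction of large data to Dodson's theorem through an inverse Strichartz estimate, are used for $s>0$ in \cite{HK1,HK2,XYZ}. Euclidean profiles on tori and their extinction go back to Ionescu--Pausader \cite{IP}. The iteration in Lemma \ref{lem_chain} is a variant of Wooley's efficient congruencing, in the form given by Li \cite{L}.\\

\noindent\textbf{Notations}

For a time interval $I$, we write $\int_I$ for $\int_I\int_\T dx\,dt$ and $\|\cdot\|_{p,I}$ for the norm of $L^p(I\times\T)$. The norm of $L^2(\T)$ is $\|\cdot\|_2$, and Fourier coefficients are normalized to be unitary. For $X\subset\R$, $v_X=P_Xv$ is the sharp projection to the frequencies in $X$, and $P_{\le N}$, $P_{>N}$ refer to $|k|$. A \emph{free wave} is a function $f=e^{it\partial_x^2}\phi$, where $\phi$ is a trigonometric polynomial. Its mass, coefficients and spectrum are those of $\phi$. We set
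$$
\cL=i\partial_t+\partial_x^2,\qquad p_\ell=6-\frac1\ell\quad(\ell\ge2),\qquad\Phi_\Lambda(z)=|z|^2\min(|z|,\Lambda)^4,
$$
and $\fm_J(f,\lambda)=|\{(t,x)\in J\times\T:|f|>\lambda\}|$. Note that $\Phi_\Lambda(z+z')\lesssim\Phi_\Lambda(z)+\Phi_\Lambda(z')$ uniformly in $\Lambda$.

\section{Preliminaries}

We first list the known results that we use.

\begin{theoremalpha}[Dodson \cite{D1,D2}]\label{thm_Dodson}
Let $M$ be admissible. Every datum in $L^2(\R)$ of mass $m\le M$ has a unique global solution $U\in C_tL^2_x\cap L^6_{t,x}$ of $\cL U=\gamma|U|^4U$. It conserves mass, $e^{-it\partial_x^2}U(t)$ converges in $L^2$ as $t\to\pm\infty$, and $\|U\|_{L^6(\R^2)}^6\le C_M\,m$.
\end{theoremalpha}

Here the factor $m$ comes from the small data theory. By the Strichartz estimates on $\R$, every distributional solution in $L^\infty_tL^2_x\cap L^6_{t,x}$ on a time interval, with mass at most $M$, is a restriction of such a solution.

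\begin{theoremalpha}[Weyl's inequality; see \cite{GT}]\label{thm_Weyl}
For $\delta>0$ and $r\ge1$, there is $C$ with the following property. Let $\psi$ be a real quadratic polynomial on $\Z^r$, and let $N_1,\dots,N_r\ge C$. If $|\sum_{0\le n_i<N_i}e^{i\psi(n)}|\ge\delta N_1\cdots N_r$, then there is an integer $1\le q\le C$ such that the coefficient $\alpha_{ij}$ of $n_in_j$ satisfies $\dist(q\alpha_{ij},2\pi\Z)\le C/(N_iN_j)$ for all $i,j$.
\end{theoremalpha}

A \emph{progression} of rank $r$ is a set $\{x_0+\sum_{i\le r}n_id_i:0\le n_i<N_i\}\subset\Z$. It is \emph{proper} if these sums are distinct. Let $\mathcal E(S)$ be the number of solutions of $k_1+k_2=k_3+k_4$ in $S$.

\begin{theoremalpha}[Balog--Szemer\'edi--Gowers, Freiman; see {\cite[Chapters 2, 3 and 5]{TV}}]\label{thm_Freiman}
(i) If $S\subset\Z$ and $\mathcal E(S)\ge\delta(\#S)^3$, then some progression of rank at most $C_\delta$ and size at most $C_\delta\#S$ contains at least $\#S/C_\delta$ points of $S$.

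(ii) A progression $P$ of rank $r$ that is not proper lies in a progression of rank less than $r$ and size at most $C_r\#P$.
\end{theoremalpha}

Projections to intervals are uniformly bounded on $L^p(\T)$ for $1<p<\infty$. For disjoint intervals $X$, Rubio de Francia's inequality \cite{R} gives
\begin{equation}\label{RdF}
\sum_X\int_\T|v_X|^p\lesssim\int_\T|v|^p\quad(2\le p\le6),\qquad\sum_X\int_\T\Phi_\Lambda(v_X)\lesssim\int_\T\Phi_\Lambda(v).
\end{equation}
The second bound follows from the cases $p=2$ and $p=6$ of the first, on splitting $v$ at height $\Lambda$.

Next, we state the linear estimates. Part (i) below localizes in time the weak-type estimate of \cite{DFGGL}. Part (iii) is due to \cite{XYZ}, where an inverse theorem is also proved. We prove all the statements in the Appendix, in the form needed here.

\begin{prop}\label{prop_lin}
Let $f$ be a free wave with mass at most $1$, spectrum $S$, and coefficients of modulus at most $\eta$. Let $|J|\le1$, $\lambda>0$, $\Lambda\ge2$ and $q\in\{2,3\}$. Then
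\begin{itemize}
\item[(i)] $\fm_J(f,\lambda)\lesssim\lambda^{-6}(|J|+\lambda\eta)$;
\item[(ii)] $\int_J|f|^q\min(|f|,\Lambda)^{6-q}\lesssim|J|\log\Lambda+\Lambda\eta$;
\item[(iii)] $\int_J|f|^6\lesssim1+|J|\log(2+\#S)$.
\end{itemize}
\end{prop}

\begin{prop}\label{prop_inv}
For each $\epsilon>0$, there is $\delta>0$ with the following property. Let $f$ be a free wave with mass at most $1$ and spectrum $S$. If $|J|\log(2+\#S)\le\delta$ and $\|f\|_{6,J}\ge\epsilon$, then there is an interval $\theta\subset\Z$ with $\#\theta\ge|J|^{-1/4}$ and $\|f_\theta\|_{\infty,J}\ge\delta(\#\theta)^{1/2}$.
\end{prop}

\section{Local-in-time estimates}\label{sec_local}

In this section, $v$ is any smooth function on $I\times\T$, where $|I|\le1$.

\begin{lem}\label{lem_Duh}
Let $\ell|I|\le1$, $\#E\le e^{C_1\ell}$ and $t_0\in I$. Let $f$ be the free wave with $f(t_0)=v_E(t_0)$. Then
$$
\sup_{t\in I}\|v_E(t)-f(t)\|_2+\|v_E-f\|_{6,I}\lesssim_{C_1}\|\cL v\|_{p_\ell/5,I},\qquad\|f\|_{6,I}\lesssim_{C_1}\|v(t_0)\|_2 .
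$$
\end{lem}

\begin{proof}
The exponent dual to $p_\ell/5$ lies in $[6,6+10/\ell]$. A free wave of mass one with spectrum in $E$ is bounded by $e^{C_1\ell/2}$. By Proposition \ref{prop_lin}(iii), its norm in $L^r(I\times\T)$ is $O(1)$ for all $r$ in that range. The claim follows from Duhamel's formula, duality and the Christ--Kiselev lemma \cite{CK}.
\end{proof}

The coefficients $a_k(t)=e^{ik^2t}\widehat v(t,k)$ satisfy
\begin{equation}\label{Holder}
|a_k(t)-a_k(t')|\lesssim|t-t'|^{1/11}\|\cL v\|_{11/10,I}.
\end{equation}
Suppose that $\|v(t)\|_2\le1$ and $\|\cL v\|_{11/10,I}\le\Lambda^6$, where $\Lambda\ge2$. Then
\begin{equation}\label{large}
E_\Lambda:=\Big\{k:\sup_I|a_k|>\Lambda^{-200}\Big\}\quad\mbox{satisfies}\quad\#E_\Lambda\le\Lambda^C,
\end{equation}
because each $k\in E_\Lambda$ has $|a_k|>\Lambda^{-200}/2$ at one of $\Lambda^{O(1)}$ fixed times. The main result of this section controls the remaining frequencies.

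\begin{prop}\label{prop_small}
Let $\ell\ge2$ and $\Lambda=e^\ell$. Suppose that $\|v(t)\|_2\le1$ on $I$ and
\begin{equation}\label{weak}
\int_I|\cL v|^{p_{\ell'}/5}\le\Lambda^5\ell'\qquad\mbox{for all }\ell'\ge2 .
\end{equation}
Then $w=v-v_{E_\Lambda}$ satisfies $\int_I\Phi_\Lambda(w)\lesssim\ell|I|+\Lambda^{-1}$.
\end{prop}

\begin{proof}
Write $\Phi=\Phi_\Lambda$. Put $\eta_1=\Lambda^{-200}$ and $\eta_{n+1}=\exp(-\eta_n^{-1/4})$, so that $\eta_{n+1}\le\eta_n^{100}$. Let $H_\eta(z)=z(1-\eta/|z|)_+$, which is a $1$-Lipschitz map. Define $w_n(t)$ by applying $H_{\eta_{n+1}}-H_{\eta_n}$ to each Fourier coefficient of $w(t)$. Then $w=\sum_{n\ge1}w_n$ and $\sum\|w_n(t)\|_2^2\le1$. Each $w_n(t)$ has at most $\eta_{n+1}^{-2}$ nonzero coefficients, all of modulus at most $\eta_n$. Set
$$
m_n(t)=\|w_n(t)\|_2^2+2^{-n},\qquad\omega_n=m_n^{-1/2}w_n .
$$

\underline{\textbf{Estimate at a fixed time.}} We claim that
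\begin{equation}\label{fixed}
\int_\T\Phi(w)\lesssim1+\sum_nm_n\int_\T\Phi(\omega_n).
\end{equation}
It suffices to treat the sum over one residue class of $n$ modulo $3$. Let $s_n$ be its partial sums. The smooth function $\Phi^*(z)=|z|^6(1+|z|^2/\Lambda^2)^{-2}$ is comparable to $\Phi$, and $|D^2\Phi^*(z)|\lesssim\min(|z|,\Lambda)^4$. For $0<\delta<1$,
$$
|\omega|^2\min(|s|,\Lambda)^4\le\delta\Phi(s)+\delta^{-2}\Phi(\omega).
$$
Hence Taylor's formula gives, with $s=s_{n-3}$,
\begin{equation}\label{Taylor}
\Phi^*(s_n)\le\Phi^*(s)+\nabla\Phi^*(s)\cdot w_n+Cm_n\big(\delta\Phi(s)+\delta^{-2}\Phi(\omega_n)\big).
\end{equation}
The linear term vanishes for $n\le3$. For $n\ge4$, the Fourier coefficients of $s$ have $\ell^1$ norm at most $R=1/\eta_{n-2}$. Since the Wiener algebra is a Banach algebra,
$$
\Big|\int_\T e^{i\zeta\cdot s}w_n\Big|+\Big|\int_\T e^{i\zeta\cdot s}\overline{w_n}\Big|\lesssim\min\big(1,e^{|\zeta|R}\eta_n\big)\qquad(\zeta\in\R^2).
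$$
Cut $\nabla\Phi^*$ off smoothly outside $|z|\le R$. The result has Fourier transform $O(R^7(1+|\zeta|)^{-3})$. We use Fourier inversion and split the integral at $|\zeta|=R^8$. Since $\eta_n\le e^{-R^{25}}$, we find $|\int_\T\nabla\Phi^*(s)\cdot w_n|\lesssim\eta_{n-2}$.

Now integrate \eqref{Taylor} and sum in $n$. As $\sum m_n\le2$, the terms containing $\delta\Phi(s)$ are absorbed by $\sup_n\int_\T\Phi^*(s_n)$ when $\delta$ is small. This proves \eqref{fixed}.

\underline{\textbf{Integration in time.}} Fix $n$, and divide $I$ into $O(\eta_n^{-1/2})$ intervals $J$ of length at most $\eta_n^{1/2}$. On each $J$, let $\widetilde w_n$ be the free wave that equals $w_n$ at the left endpoint. Define $\widetilde m_n$ and $\widetilde\omega_n$ from $\widetilde w_n$ as above, and let $e_n(t)=\|w_n(t)-\widetilde w_n(t)\|_2^2$.

The difference $w_n(t)-\widetilde w_n(t)$ has at most $2e^{2\ell'}$ frequencies, where $\ell'=\eta_n^{-1/4}$. Lemma \ref{lem_Duh} and the Lipschitz property of $H_\eta$ give
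$$
\sup_Je_n\lesssim\min\big(1,\|\cL v\|_{p_{\ell'}/5,J}\big)^2\le\int_J|\cL v|^{p_{\ell'}/5}.
$$
Thus $\int_Ie_n\,dt\lesssim\Lambda^5\eta_n^{1/4}$ by \eqref{weak}. We also have $\|\omega_n-\widetilde\omega_n\|_2^2\lesssim2^ne_n$ and $m_n\le2\widetilde m_n+2e_n$. Therefore
$$
m_n\int_\T\Phi(\omega_n)\lesssim\widetilde m_n\int_\T\Phi(\widetilde\omega_n)+2^n\Lambda^4e_n .
$$
By Proposition \ref{prop_lin}(ii), $\int_J\Phi(\widetilde\omega_n)\lesssim\ell|J|+\Lambda2^{n/2}\eta_n$. Summing over $J$ and using $\widetilde m_n\le2m_n+2e_n$, we obtain
$$
\int_Im_n\Phi(\omega_n)\lesssim\ell\int_Im_n\,dt+2^n\Lambda^9\eta_n^{1/4}.
$$
Summation in $n$ and \eqref{fixed} finish the proof.
\end{proof}

To pass from $\Phi_\Lambda$ to powers, we use the elementary inequality
\begin{equation}\label{convert}
|z|^{p_\ell}\le1+\Phi_{\exp(\ell)}(z)+\sum_{j\ge0}e^{-2^j}\Phi_{\exp(2^{j+1}\ell)}(z).
\end{equation}

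\begin{cor}\label{cor_lin}
Let $|I_0|=T\le1$ and $K\ge1$. Suppose that $\|v(t)\|_2\le1$ on $I_0$ and that $\int_{I_0}|\cL v|^{p_\ell/5}\le K(1+\ell T)$ for all $\ell\ge2$. Then, for all $\ell\ge2$,
$$
\int_{I_0}\Phi_{\exp(\ell)}(v)+\int_{I_0}|v|^{p_\ell}\lesssim K(1+\ell T).
$$
\end{cor}

\begin{proof}
By \eqref{convert}, it suffices to bound the first term. Let $\Lambda=e^\ell$. The bound is trivial if $\Lambda^4\le K$. Otherwise \eqref{weak} holds. Divide $I_0$ into $O(K(1+\ell T))$ intervals $I$ with $\ell|I|\le1$ and $\int_I|\cL v|^{p_\ell/5}\le1$. Each contributes $O(1)$, by \eqref{large}, Lemma \ref{lem_Duh} and Proposition \ref{prop_small}.
\end{proof}

On an interval $I_0$ of length $T\le1$, define
$$
\|v\|_{\cS}=\sup_{\ell\ge2}\frac{\|v\|_{p_\ell,I_0}}{(1+\ell T)^{1/p_\ell}},\qquad
\|F\|_{\cN}=\sup_{\ell\ge2}\frac{\|F\|_{p_\ell/5,I_0}}{(1+\ell T)^{5/p_\ell}},
$$
and $\|v\|_{\cZ}=\|v\|_{L^\infty L^2}+\|\cL v\|_{\cN}$. H\"older's inequality and Corollary \ref{cor_lin} give
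\begin{equation}\label{GN}
\|v_1\cdots v_5\|_{\cN}\le\prod_{i=1}^5\|v_i\|_{\cS},\qquad
\|v\|_{\cS}\lesssim\|v\|_{L^\infty L^2}+\|v\|_{L^\infty L^2}^{3/4}\|\cL v\|_{\cN}^{1/4}.
\end{equation}
For the second bound, normalize $\|v\|_{L^\infty L^2}=1$ and take $K=\max(1,\|\cL v\|_{\cN})^{6/5}$.

\section{Proof of Theorem \ref{main2}}\label{sec_bound}

We may assume that $M\ge1$. For a solution of \eqref{NLS}, Corollary \ref{cor_lin} only returns the inequality $K\lesssim_MK$. The next proposition supplies the missing gain. Its point is that $C_M$ does not depend on $b$.

\begin{prop}\label{prop_key}
There is $C_M$ such that, for each $b\ge1$, the following holds for some $c=c(M,b)>0$. Let $u$ be a smooth solution of mass at most $M$, and let $\Lambda=e^\ell$. If
$$
\ell\ge\frac1c,\qquad\ell|I|\le c,\qquad\int_I|u|^{p_\ell}\le b,\qquad\int_I|u|^{p_{\ell'}}\le\Lambda^5\ell'\quad\mbox{for all }\ell'\ge2,
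$$
then $\int_I\Phi_\Lambda(u)\le C_M$.
\end{prop}

\begin{proof}
Fix $b$, and take a sequence of triples $(u,I,\ell)$ that satisfy the hypotheses with $c\to0$. We omit the index of the sequence and pass to subsequences freely. It suffices to bound $\limsup\int_I\Phi_\Lambda(u)$ along a subsequence in terms of $M$.

\underline{\textbf{Frames.}} A \emph{frame} is a sequence $\cO=(R,\xi,t_0,x_0)$ with $R\to\infty$, $\log R=O(\ell)$, $\xi\in\Z$ and $(t_0,x_0)\in I\times\T$. For a function $v$ on $I\times\T$, put
\begin{equation}\label{rescale}
v^{\cO}(s,y)=R^{-1/2}e^{-i(\xi x-\xi^2t)}v(t,x),\qquad t=t_0+\frac s{R^2},\quad x=x_0+2\xi(t-t_0)+\frac yR,
\end{equation}
if $t\in I$ and $|y|\le\pi R$, and $v^{\cO}=0$ otherwise. This change of variables preserves the equation, the mass and the $L^6$ norm, and
$$
\int_I\Phi_\Lambda(v)=\int_{\R^2}\Phi_{\Lambda R^{-1/2}}(v^{\cO}).
$$
Let $I_{\cO}=\lim R^2(I-t_0)$ and $\Lambda_{\cO}=\lim\Lambda R^{-1/2}\in[0,\infty]$.

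For $\widehat\varphi\in C_c^\infty(\R)$, let $\varphi_{\cO}$ be the free wave for which the right side of \eqref{rescale} equals $\sum_{m\in\Z}(e^{is\partial_y^2}\varphi)(y+2\pi Rm)$. By Poisson summation, it has $O(R)$ coefficients, each of size $O(R^{-1/2})$.

Suppose that $|\varphi_{\cO}(t,x)|\ge\epsilon R^{1/2}$ with $t\in I$. Summation by parts and Theorem \ref{thm_Weyl} show that $t-t_0$ is within $O_\epsilon(R^{-2})$ of a number $2\pi a/q$ with $q=O_\epsilon(1)$. Since $|I|\to0$, we have $a=0$. Thus
\begin{equation}\label{extinct}
|\varphi_{\cO}|\le\epsilon R^{1/2}\qquad\mbox{for }t\in I\mbox{ with }R^2|t-t_0|\ge C_{\epsilon,\varphi}.
\end{equation}
By Proposition \ref{prop_lin}(i), the values below $\epsilon R^{1/2}$ contribute $O(|I|\log R+\epsilon)$ to $\int_I|\varphi_{\cO}|^6$. Consequently,
\begin{equation}\label{L6conv}
(\varphi_{\cO})^{\cO}\to\mathbf 1_{I_{\cO}}(s)\,e^{is\partial_y^2}\varphi\qquad\mbox{in }L^6(\R^2).
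\end{equation}

Two frames are \emph{equivalent} if
$$
\Big|\log\frac R{R'}\Big|+\frac{|\xi-\xi'|}R+R^2|t_0-t_0'|+R\dist\big(x_0'-x_0-2\xi(t_0'-t_0),2\pi\Z\big)
$$
is b\hspace{0pt}ounded, and \emph{orthogonal} if it tends to infinity. Orthogonal frames have two properties.

First, $\langle\varphi_{\cO},\varphi'_{\cO'}\rangle_{L^2(\T)}\to0$. If one of the first two terms diverges, this follows from the sizes and supports of the coefficients. Otherwise, evaluate at time $t_0'$, and use \eqref{extinct} or the spatial decay of $e^{is\partial_y^2}\varphi$.

Second, if $R\lesssim R'$, then the subsets of $I\times\T$ that correspond to fixed compact sets in the two coordinate systems meet in a set of measure $o(R^{-3})$.

\underline{\textbf{Decomposition.}} Let $\epsilon>0$. Apply \eqref{large} and Proposition \ref{prop_small} to $M^{-1/2}u$. This gives a set $E$ with $\#E\le\Lambda^C$ and $\int_I\Phi_\Lambda(u-u_E)\to0$. Divide $I$ into $Q$ intervals, on each of which $\int|u|^{p_\ell}\le b/Q$. By Lemma \ref{lem_Duh}, $u_E$ differs from a function that is a free wave on each interval by $O((b^5Q^{-4})^{1/6})$ in $L^6(I\times\T)$. Fix $Q$ so that this error is small in terms of $\epsilon$.

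Let $f$ be one of these free waves. If $\|f\|_{6,I}$ exceeds a given threshold, Proposition \ref{prop_inv} gives an interval $\theta$ and a point $(t_0,x_0)$ at which $|f_\theta|\gtrsim(\#\theta)^{1/2}$. Then $\cO=(\#\theta,\min\theta,t_0,x_0)$ is a frame, because $|f_\theta|\le\Lambda^C$. Taking $\widehat\varphi$ close to $\mathbf 1_{[0,1]}$, we get $|\langle f,\varphi_{\cO}\rangle|\gtrsim1$. Subtracting the projection on $\varphi_{\cO}$ lowers the mass of $f$ by a fixed amount. After finitely many steps, the remainder is below the threshold.

Now use \eqref{L6conv}, group equivalent frames, and approximate the limits by functions in $C_c(\R^2)$. We obtain finitely many orthogonal frames $\cO_j$ and a decomposition
\begin{equation}\label{decomp}
u=\sum_jv_j+r,\qquad v_j^{\cO_j}\to V_j\ \mbox{ in }L^6(\R^2),\qquad\limsup\int_I\Phi_\Lambda(r)\le\epsilon .
\end{equation}
Here the functions $v_j^{\cO_j}$ are uniformly bounded and supported in fixed compact sets. By the second property above, we may remove the overlaps and assume that the $v_j$ vanish outside disjoint sets $X_j$ whose images exhaust, in measure, the support of $V_j$. By a diagonal argument, such decompositions exist for all $\epsilon=1/m$ along one subsequence.

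\underline{\textbf{Limits on the line.}} Let $\cO$ be a frame of the decomposition with $\epsilon=1$, and suppose that $\Lambda_{\cO}>0$. In each of the decompositions \eqref{decomp}, the functions $v_j^{\cO}$ converge locally in measure along a subsequence, and $\limsup\int\Phi_{\Lambda R^{-1/2}}(r^{\cO})\le\epsilon$. Hence $u^{\cO}$ converges locally in measure to some $U$. Since $R=O(\Lambda^2)$,
$$
\int_{\R^2}|u^{\cO}|^{p_\ell}=R^{1/(2\ell)}\int_I|u|^{p_\ell}=O(b).
$$
Thus the convergence holds in $L^5_{\rm loc}$. The limit lies in $L^6_{s,y}\cap L^\infty_sL^2_y$, has mass at most $M$, and solves the equation on $I_{\cO}\times\R$. So Theorem \ref{thm_Dodson} applies to $U$.

Denote these limits by $U_j$ and their masses by $m_j$. Frames with $\Lambda_{\cO_j}=0$ or $|I_{\cO_j}|=0$ contribute nothing below and are left out. As $r=u-v_j$ on $X_j$, Fatou's lemma gives
$$
\sum_j\int_{\{V_j\ne0\}}\Phi_{\Lambda_{\cO_j}}(U_j-V_j)\le1.
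$$
It follows that
\begin{equation}\label{sumU}
\limsup\int_I\Phi_\Lambda(u)\lesssim1+\sum_j\int\Phi_{\Lambda_{\cO_j}}(V_j)\lesssim1+\sum_j\|U_j\|_{L^6}^6\lesssim1+C_M\sum_jm_j .
\end{equation}

\underline{\textbf{The total mass.}} Fix $j$ with $m_j>0$, and write $\cO=\cO_j$, $s_-=\inf I_{\cO}\in[-\infty,0]$ and $t_-=\inf I$. The function $e^{-is\partial_y^2}U_j(s)$ has an $L^2$ limit $U_-$ of mass $m_j$ as $s\downarrow s_-$. Choose $\widehat\varphi\in C_c^\infty$ with $\|\varphi\|_{L^2}=1$ and $|\langle U_-,\varphi\rangle|>m_j^{1/2}/2$.

For almost every $s\in I_{\cO}$ and $t=t_0+s/R^2$, the pairing $\langle u(t),\varphi_{\cO}(t)\rangle$ converges to $\langle U_j(s),e^{is\partial_y^2}\varphi\rangle$. Its variation over $[t_-,t]$ is at most
$$
\int_{[t_-,t]}|u|^5|\varphi_{\cO}|\le b\,\|\varphi_{\cO}\|_{\rho,[t_-,t]},\qquad\rho=\frac{p_\ell}{p_\ell-5}\le6+\frac{10}\ell .
$$
Since $|\varphi_{\cO}|\lesssim\Lambda$, \eqref{L6conv} bounds the upper limit of the right side by a multiple of $\|e^{is\partial_y^2}\varphi\|_{L^6((s_-,s)\times\R)}$. This tends to $0$ as $s\downarrow s_-$. Hence
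$$
\liminf|\langle u(t_-),\varphi_{\cO}(t_-)\rangle|\ge\tfrac12m_j^{1/2}.
$$
The waves $\varphi_{\cO}$ for different $j$ are asymptotically orthonormal. Bessel's inequality gives $\sum m_j\le4M$, and \eqref{sumU} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} for smooth solutions]
It suffices to treat an interval $I_0$ of length $T\le1$ and exponents $p=p_\ell$. The number
$$
K=\sup_{\ell\ge2}\frac1{1+\ell T}\int_{I_0}|u|^{p_\ell}
$$
is finite because $u$ is smooth. Let $b$ be chosen below, and suppose that $K$ is large in terms of $M$ and $b$. We claim that, for all $\ell\ge2$ and $\Lambda=e^\ell$,
\begin{equation}\label{gain}
\int_{I_0}\Phi_\Lambda(u)\lesssim_M\frac Kb(1+\ell T).
\end{equation}
This is trivial if $\Lambda^4\le K/b$. Otherwise $\ell$ is large, and $K(1+\ell'T)\le\Lambda^5\ell'$ for all $\ell'\ge2$. Divide $I_0$ into $O(K(1+\ell T)/b)$ intervals $I$ with $\int_I|u|^{p_\ell}\le b$ and $\ell|I|\le b/K$. Proposition \ref{prop_key} applies to each of them, which proves \eqref{gain}.

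By \eqref{convert}, we get $K\le2\pi+C_M'K/b$. With $b=2C_M'$, this is impossible for large $K$. Thus $K$ is bounded in terms of $M$.
\end{proof}

\section{Estimates for separated frequencies}\label{sec_sep}

Let $0<\epsilon\le1/2$. We call two intervals $A,B\subset\Z$ \emph{$\epsilon$-separated} if there is $d\ge2$ such that
$$
\dist(A,B)\ge d,\qquad\diam A\le d^{1-\epsilon},\qquad A\cup B\subset[-d^{20},d^{20}].
$$
The aim of this section is the following estimate.

\begin{prop}\label{prop_sep}
Let $|I_0|=T\le1$ and $L_*\ge2$. Let $\mathcal W$ be a family of at most $L_*$ disjoint subsets of $[-2^{L_*},2^{L_*}]$. Suppose that each $W\in\mathcal W$ contains intervals $A,B,X_1,\dots,X_4$, where $A$ and $B$ are $\epsilon$-separated. Then, for every smooth $v$,
$$
\sum_{W\in\mathcal W}\int_{I_0}|v_Av_Bv_{X_1}\cdots v_{X_4}|\lesssim\Big(1+\frac T\epsilon+T\log L_*\Big)\|v\|_{\cZ}^6 .
$$
\end{prop}

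We begin with free waves. Let $\lambda=e^\ell$ with $\epsilon\ell\ge C_0$, where $C_0$ is a large absolute constant. Put
$$
\Psi(z)=|z|^3\min(|z|,\lambda^4)^3,\qquad\chi_J(t)=\big(1+\dist(t,J)/|J|\big)^{-2}.
$$
Integrals against $\chi_J$ are over $\R\times\T$.

\begin{lem}\label{lem_chain}
Let $A,B$ be $\epsilon$-separated. There are families $\cP_j$, $j\ge1$, of disjoint subintervals of $A\cup B$ with the following property. If $f$ is a free wave of mass at most $1$ and $1/d\le|J|\le1$, then
$$
\int_J\mathbf 1_{\{|f_A|>\lambda\}}\min(|f_A|,\lambda^3)^4|f_B|^2\lesssim\lambda^{-\epsilon/5}\sum_{j\ge0}2^{-j}Y_j+\lambda^{-50}.
$$
Here $Y_0=\int\chi_J\Psi(f_A)$ and, with $m_\theta=\|f_\theta\|_2^2$,
$$
Y_j=\sum_{\theta\in\cP_j,\ m_\theta\ge\lambda^{-120}}m_\theta\int\chi_J\Psi(m_\theta^{-1/2}f_\theta)\qquad(j\ge1).
$$
\end{lem}

\begin{proof}
Let $j_*$ be the least $j$ with $2^j\epsilon>1/2$, and put $\rho_j=d^{1-2^j\epsilon}$. Start from $\cP_{-1}=\{B\}$ and $\cP_0=\{A\}$. For $0\le j<j_*$, form $\cP_{j+1}$ by cutting the members of $\cP_{j-1}$ into consecutive pieces of length $\rho_{j+1}=\rho_j^2/d$. The later families are empty.

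Call $\theta\in\cP_j$ \emph{heavy} if $j\le0$ or $m_\theta\ge\lambda^{-120}$. For $j=0$ we use the value $m_A=1$. Write $g_\theta=m_\theta^{-1/2}f_\theta$ and $\chi=\chi_J$, and set
$$
\Theta_\mu(z)=\mathbf 1_{\{|z|>\mu\}}|z|\min(|z|,\lambda^3)^3,\qquad
\mu_j=\lambda^{1-(2^j-1)\epsilon/10},\qquad\delta_j=C_1\lambda^{-2^j\epsilon/10}.
$$
The constant $C_1$ is fixed below, and $C_0$ is so large that $\delta_j\le1$. For nonnegative $F$ and $G$, define the symmetric expression
$$
[F,G]=\sup_{z=(z_1,z_2)\in\R^2}\int\min\big(\chi(t),\chi(t+z_1)\big)F(t,x)\,G((t,x)+z).
$$
Let $X_j$ be the sum of $m_\theta[\Theta_{\mu_j}(g_\theta),|f_{\theta'}|^2]$ over all heavy $\theta\in\cP_j$ and heavy $\theta'\in\cP_{j-1}$. The integral in the lemma is at most $X_0$, and $X_{j_*+1}=0$. We claim that
\begin{equation}\label{recursion}
X_j\le C\delta_j^2(Y_j+Y_{j+1})+C\delta_j^{-2}X_{j+1}+C\lambda^{-51}\qquad(0\le j\le j_*),
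\end{equation}
where $C$ does not depend on $C_1$. Since $\delta_{j+1}=\delta_j^2/C_1$, the choice $C_1^2\ge2C$ then gives $\delta_0^{-2}X_0\lesssim\sum2^{-j}Y_j+\lambda^{-50}$, which is the lemma.

To prove \eqref{recursion}, fix a heavy $\theta\in\cP_j$ and a point $\xi\in\theta$. Let $\rho=\max(\rho_j,d^{1/2})$ and $y_s=\rho^{-2}s\,(1,2\xi)$. As a function of $s$, the translate $g_\theta(\cdot+y_s)$ has frequencies in an interval of length $1$. Hence
$$
|g_\theta|\lesssim\int|g_\theta(\cdot+y_s)|(1+|s|)^{-6}ds.
$$
Where $|g_\theta|>\mu_j$, we may discard from this integral the values below $c\mu_j$. The function $r\min(r,\lambda^3)^3$ is comparable to a convex function. So Jensen's inequality gives
\begin{equation}\label{locconst}
\Theta_{\mu_j}(g_\theta)\lesssim\int\Theta_{c\mu_j}(g_\theta(\cdot+y_s))(1+|s|)^{-6}ds .
\end{equation}

Choose $\omega(s)\sim(1+|s|)^{-4}$ with Fourier transform supported in $[-1,1]$, and let $\mathcal AG=\int G(\cdot+y_s)\omega(s)\,ds$. A shift by $y_s$ changes $\chi$ by a factor $O((1+|s|)^2)$, because $\rho^{-2}\le|J|$. By \eqref{locconst}, in each integral defining $X_j$ we may therefore replace $\Theta_{\mu_j}(g_\theta)$ by $\Theta_{c\mu_j}(g_\theta)$ and $|f_{\theta'}|^2$ by $\mathcal A|f_{\theta'}|^2$.

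A pair $k,k'\in\theta'$ contributes to $\mathcal A|f_{\theta'}|^2$ only if $|k-k'|\,|k+k'-2\xi|\le\rho^2$. This forces $|k-k'|\le\rho^2/(2d)$. For $j=j_*$, it means that $\mathcal A|f_{\theta'}|^2$ is a constant multiple of $\|f_{\theta'}\|_2^2$. Then \eqref{recursion} follows from $\Theta_\mu\le\mu^{-2}\Psi$ and $\mu_j\ge\lambda^{9/10}$. For $j<j_*$, only equal or adjacent pieces interact, so
$$
\mathcal A|f_{\theta'}|^2\le3\sum_{\theta''\in\cP_{j+1},\ \theta''\subset\theta'}\mathcal A|f_{\theta''}|^2 .
$$

Consider first the pieces $\theta''$ that are not heavy. The pair $(k-k',k^2-k'^2)$ determines $k$ and $k'$ when $k\ne k'$. So the nonconstant parts of the functions $|f_{\theta''}|^2$, translated in any way, are orthogonal in $L^2(\T^2)$. Their sum has squared norm $O(\sum m_{\theta''}^2)=O(\lambda^{-120})$. Since $\Theta_\mu(z)\le\lambda^9|z|$, these pieces contribute at most
$$
Cm_\theta\Big(\mu_j^{-2}\int\chi\Psi(g_\theta)+\lambda^{-51}\Big).
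$$

A heavy piece contributes at most $Cm_\theta m_{\theta''}[\Theta_{c\mu_j}(g_\theta),|g_{\theta''}|^2]$. For $\lambda^{-1}\le\delta\le1$, we have
$$
\Theta_\mu(z)|z'|^2\le\delta^2\big(\Psi(z)+\Psi(z')\big)+\delta^{-2}\Theta_{\delta\mu}(z')|z|^2 .
$$
This is checked separately for $|z'|\le\delta|z|$, for $|z'|\ge|z|/\delta$, and in between. We take $\delta=\delta_j$ and note that $c\delta_j\mu_j\ge\mu_{j+1}$ when $C_1\ge1/c$. Summing over $\theta$ and $\theta''$ gives \eqref{recursion}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_sep}]
Normalize $\|v\|_{\cZ}=1/2$. For each $W$, let $\mu=\min(|v_A|,|v_B|)$, and let $h$ be the largest modulus of the six factors. The integrand is at most $\mu h^5$. Put $\ell_0=C_0/\epsilon+\log L_*$. For $\ell\ge\ell_0$ and $\lambda=e^\ell$, let $\Gamma(r)=(\min(r,\lambda^3)-\lambda)_+^6$. We first show that
\begin{equation}\label{level}
\sum_W\int_{I_0}\Gamma(\mu)\lesssim(1+\ell T)\lambda^{-\epsilon/10}.
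\end{equation}

\underline{\textbf{Reduction to free waves.}} Let $Q=\lambda^{\epsilon/10}$. Divide $I_0$ into $O(Q(1+\ell T))$ intervals $I$ with $\ell|I|\le1$ and $\int_I|\cL v|^{p_\ell/5}\le1/Q$. Fix one of them, and an interval $I^*\supset I$ of length $1/\ell$. Let $E=E_\lambda\cup\{|k|\le\lambda^{800}\}$, with $E_\lambda$ as in \eqref{large}. By Lemma \ref{lem_Duh}, there is a free wave $g$ with spectrum in $E$ and mass at most $1/4$ such that $\|v_E-g\|_{6,I}^6\lesssim Q^{-5}$.

Let $w=P_{\le2^{L_*}}(v-v_E)$. Cover $I$ by consecutive intervals $J$ of length $\lambda^{-40}$. On $J\cap I$, let $w^J$ be the free wave that equals $w$ at the left endpoint. Its coefficients are at most $\lambda^{-200}$. As in the proof of Proposition \ref{prop_small}, now with $\ell'=L_*\le\lambda$,
$$
\sum_J\int_{J\cap I}|w-w^J|^2\lesssim\lambda^{-39}.
$$
The function $\Gamma^{1/6}$ is $1$-Lipschitz and bounded by $\lambda^3$. By \eqref{RdF}, replacing $v$ by $f=g+w^J$ on each $J\cap I$ therefore costs a constant factor and an error $O(Q^{-5}+\lambda^{-27})$ in $\sum_W\int_I\Gamma(\mu)$.

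\underline{\textbf{Use of Lemma \ref{lem_chain}.}} Consider first the sets $W$ with $d\ge\lambda^{40}$. For each $W$ and $J$, put $m=\|f_{A\cup B}\|_2^2+\lambda^{-1}\le1$, and apply the lemma to $m^{-1/2}f_{A\cup B}$. Since $\sum_Wm\lesssim1$, this gives
$$
\sum_{W,J}\int_J\Gamma\big(\min(|f_A|,|f_B|)\big)\lesssim\lambda^{-\epsilon/5}\sum_j2^{-j}\sum_{W,J}mY_j+\lambda^{-9}.
$$
Each $mY_j$ is a sum of terms $m_\theta\int\chi_J\Psi(m_\theta^{-1/2}f_\theta)$. Here $m_\theta$ is at least $\lambda^{-121}$ and at least $\|g_\theta\|_2^2+\|w^J_\theta\|_2^2$. For fixed $j$ and $J$, the intervals $\theta$ are disjoint and $\sum m_\theta\lesssim1$.

We split $f_\theta=g_\theta+w_\theta^J$. By Proposition \ref{prop_lin}(ii) on the translates of $J$, the second part contributes $O(m_\theta\ell|J|)$. The first part contributes at most $C\|g_\theta\|_2^{-4}\int\chi_J|g_\theta|^6$. Since $\sum_J\chi_J\lesssim\chi_{I^*}$, Proposition \ref{prop_lin}(iii) bounds the sum of this over $J$ by $C\|g_\theta\|_2^2$. Hence $\sum_{W,J}mY_j\lesssim1$ for every $j$.

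If $\lambda\le d<\lambda^{40}$, then $A\cup B\subset E$. We apply the lemma once, on $I^*$, to the free wave $g$, and obtain the same bound. If $d<\lambda$, then $|f_A|\le\lambda$ and there is nothing to estimate. Thus each $I$ contributes $O(\lambda^{-\epsilon/5})$, which proves \eqref{level}.

\underline{\textbf{Summation over the levels.}} Where $2\lambda<\mu\le2\lambda^2$, Young's inequality gives
$$
\mu h^5\lesssim\tau^{-5}\Gamma(\mu)+\tau\Phi_{\lambda^6}(h)+\lambda^{-1}h^{11/2},\qquad\tau=\lambda^{-\epsilon/60}.
$$
By \eqref{level}, \eqref{RdF} and Corollary \ref{cor_lin}, these regions contribute $O((1+\ell T)e^{-\epsilon\ell/60})$ in total. The sum over $\ell=2^i\ell_0$, $i\ge0$, is $O(1+T/\epsilon)$.

Where $\mu\le2e^{\ell_0}$, we have $\mu h^5\lesssim\Phi_{\exp(6\ell_0)}(h)+h^{11/2}$. These regions contribute $O(1+\ell_0T)$. The proof is complete.
\end{proof}

Frequencies that are very far apart can be treated directly.

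\begin{lem}\label{lem_far}
Let $u$ be a smooth solution of admissible mass at most $M$, and let $|I_0|\le1$. Let $A\subset[-R,R]$, where $R\ge2$, and let $B$ be an interval in $\{|k|>R^{10}\}$. Then
$$
\int_{I_0}|u_A|^5|u_B|^2\le\|u_A\|_{5,I_0}^5\|u_B\|_{L^\infty L^2}^2+C_MR^{-1}.
$$
\end{lem}

\begin{proof}
Let $V=|u_A|^5$ and $\beta(t)=1+\|u(t)\|_{L^5(\T)}^5$. By Theorem \ref{main2}, $\int_{I_0}\beta\,dt\lesssim_M1$. Bernstein's inequality and the equation give $\|V\|_{H^1(\T)}\lesssim_MR^3$ and $\|\partial_tV\|_{H^1(\T)}\lesssim_MR^5\beta$. These norms control the $\ell^1$ norms of the Fourier coefficients.

Expand $|u_B|^2$ in terms of $a_k=e^{ik^2t}\widehat u(t,k)$. The diagonal terms give the main term. The others are constant multiples of
$$
\int_{I_0}\widehat V(t,k'-k)\,a_k\overline{a_{k'}}\,e^{-i(k^2-k'^2)t}dt,\qquad\mbox{where}\quad|k^2-k'^2|\ge|k|+|k'|>R^{10}.
$$
Integrate by parts in $t$. The boundary terms and the terms containing $\partial_tV$ sum to $O_M(R^{-5})$. Since $|\partial_ta_k|\le\beta$ and $\sum_{k\in B}|a_k|/|k|\lesssim_MR^{-5}$, the remaining terms sum to $O_M(R^{-2})$.
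\end{proof}

\section{Global-in-time compactness}\label{sec_global}

In this section, we prove Theorem \ref{main1}. Implicit constants may depend on $M$.

\begin{prop}\label{prop_compact}
There is $T=T(M)>0$ with the following property. Let $\mathcal U$ be a family of smooth solutions of mass at most $M$ whose initial data form a precompact subset of $L^2(\T)$. Then $\mathcal U$ is precompact in $C([0,T];L^2(\T))$.
\end{prop}

\begin{proof}
Let $I_0=[0,T]$ with $T\le1$. By Theorem \ref{main2}, $\|u\|_{\cS}\lesssim1$ on $\mathcal U$. By \eqref{Holder}, each Fourier coefficient is equicontinuous on $\mathcal U$. It therefore suffices to show that
$$
\tau:=\lim_{N\to\infty}\sup_{u\in\mathcal U}\|P_{>N}u\|_{L^\infty L^2}=0.
$$
Let $\sigma=\limsup_N\sup_{\mathcal U}\|P_{>N}u\|_{\cS}$, which is finite. The nonlinearity of $P_{\le N/5}u$ has no frequencies above $N$. So \eqref{GN} gives $\|P_{>N}\cL u\|_{\cN}\lesssim\|P_{>N/5}u\|_{\cS}$, and then $\sigma\lesssim\tau+\tau^{3/4}\sigma^{1/4}$. Hence $\sigma\lesssim\tau$, and
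\begin{equation}\label{tail}
\limsup_{N\to\infty}\sup_{\mathcal U}\|P_{>N}u\|_{\cZ}\lesssim\tau .
\end{equation}

Define the flux
$$
\cF_j(v)=\operatorname{Im}\int_\T|v|^4\,P_{>2^j}v\,\overline{P_{\le2^j}v}\,dx,\qquad\mbox{so that}\qquad\Big|\frac d{dt}\|P_{>2^j}u\|_2^2\Big|=2|\cF_j(u)|.
$$
For a large integer $n_0$, we use the average
$$
\operatorname{Av}_jb_j=\frac1{n_0}\sum_{n=n_0}^{2n_0-1}\frac1{2^n}\sum_{2^n<j\le2^{n+1}}b_j .
$$
The initial data are precompact, and $\|P_{>2^j}u(t)\|_2$ decreases in $j$. Therefore
\begin{equation}\label{flux}
\tau^2\le2\limsup_{n_0\to\infty}\sup_{\mathcal U}\operatorname{Av}_j\int_0^T|\cF_j(u)|\,dt .
\end{equation}

For $L=2^n$ and $L<j\le2L$, introduce the increasing sets
$$
W_\kappa=\{2^{j-\kappa}<|k|\le2^{j+\kappa}\}\quad(\kappa=4,8,\dots,L/2),\qquad W_L=\{2^{j/10}<|k|\le2^{10j}\}.
$$
Put $N_0=2^{2^{n_0}/10}$, $v=P_{>N_0}u$ and $z=\|v\|_{\cZ}$. Then
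$$
\cF_j(u)=\cF_j(v_{W_4})+\sum_{\kappa\le L/2}\big(\cF_j(v_{W_{2\kappa}})-\cF_j(v_{W_\kappa})\big)+\big(\cF_j(u)-\cF_j(u_{W_L})\big).
$$
We estimate the three parts in turn.

\underline{\textbf{Nearby frequencies.}} The function $P_{\le2^{2L+4}}v$ is bounded by $C2^Lz$. So \eqref{RdF} and Corollary \ref{cor_lin} give
$$
\sum_{L<j\le2L}\int_0^T|\cF_j(v_{W_4})|\,dt\lesssim\|P_{\le2^{2L+4}}v\|_{6,I_0}^6\lesssim(1+LT)z^6 .
$$
The first part thus has average $O((T+1/n_0)z^6)$.

\underline{\textbf{Intermediate frequencies.}} Expand $\cF_j(v_{W_{2\kappa}})-\cF_j(v_{W_\kappa})$ into $O(1)$ integrals of six factors, each projected to an interval in $W_{2\kappa}$. In every integral, one factor has frequencies outside $W_\kappa$. Also, one factor has frequencies $|k|\le2^j$ and another has $|k|>2^j$. So two of the intervals satisfy
$$
A\subset[-R,R],\qquad B\subset\{|k|>2^\kappa R\},\qquad R\in\{2^j,2^{j-\kappa}\}.
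$$
They are $\epsilon$-separated with $d=2^{\kappa-1}R$ and $\epsilon=\kappa/(6L)$.

Fix the value of $\epsilon$. For each $n$, divide the range of $j$ into blocks of $\kappa$ consecutive integers, and select from each block the $j$ with the largest contribution. This replaces the weight $1/L$ by $\kappa/L=6\epsilon$. The selected sets $W_{2\kappa}$, for all $n$ together, split into $O(1)$ families of disjoint sets. Proposition \ref{prop_sep}, with $L_*=10\cdot4^{n_0}$, bounds their contribution to the average by
$$
\frac{C\epsilon}{n_0}\Big(1+\frac T\epsilon+Tn_0\Big)z^6 .
$$
There are $O(n_0)$ values of $\epsilon$, and their sum is $O(1)$. So the second part also has average $O((T+1/n_0)z^6)$.

\underline{\textbf{Distant frequencies.}} Expand the third part in the same way. Each integral contains factors $u_A$ and $u_B$ as in Lemma \ref{lem_far}, with $R\in\{2^j,2^{j/10}\}$ and hence $R\ge N_0$. The six frequencies have signed sum zero. So, after one more splitting, a third factor has frequencies above $R$. H\"older's inequality bounds the integral by
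$$
C\|u_Au_B\|_{25/8,I_0}\|v\|_{100/17,I_0}\|u\|_{100/17,I_0}^3\lesssim\Big(\int_{I_0}|u_A|^5|u_B|^2\Big)^{1/5}\|u_B\|_{5,I_0}^{3/5}\,z .
$$
We have $\|u_B\|_{5,I_0}\lesssim z$ and $\|u\|_{5,I_0}\lesssim T^{1/55}\|u\|_{11/2,I_0}\lesssim T^{1/55}$. By Lemma \ref{lem_far}, the third part is $O(T^{1/55}z^2+N_0^{-1/5})$.

We insert the three bounds into \eqref{flux} and use \eqref{tail}. Since $\tau^2\le M$, this gives
$$
\tau^2\le C_MT^{1/55}\tau^2.
$$
Thus $\tau=0$ when $T$ is small in terms of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $u_n$ be the solutions with data $\phi_n$; one may take $\phi_n=P_{\le n}\phi$. By Proposition \ref{prop_compact}, the sequence is precompact in $C([0,T];L^2)$. In particular, $\{u_n(T)\}$ is precompact in $L^2$. Since $T$ depends only on $M$, we can repeat the argument on $[T,2T]$, and so on. Negative times follow from the symmetry $u(t)\mapsto\overline{u(-t)}$.

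A subsequence therefore converges in $L^2$, locally uniformly in time, to some $u\in C(\R;L^2)$ with $u(0)=\phi$ and constant mass. By Fatou's lemma, $u$ satisfies \eqref{main-bound}, which completes the proof of Theorem \ref{main2}. By interpolation, the convergence also holds in $L^5_{\rm loc}(\R\times\T)$. Hence $u$ solves \eqref{NLS}.
\end{proof}

\section{Appendix}

Here we prove Propositions \ref{prop_lin} and \ref{prop_inv}. The first lemma combines the broad--narrow argument of Bourgain--Guth \cite{BG} with the high-low idea of \cite{GMW}. It uses blocks of equal mass; compare the blocks of equal cardinality in \cite{CDW}.

\begin{lem}\label{lem_step}
For each integer $K\ge2$, there is $C_K$ with the following property. Let $f$ be a free wave with mass at most $1$, spectrum $S$, and coefficients bounded by $\eta$. Suppose that $|J|\le1$, $\lambda\ge C_K$ and $\eta\le\min(|J|,2/\lambda)$. Then there are disjoint intervals $A_i$ with $\|f_{A_i}\|_2^2\le2/K$ such that, for every $n_0\ge1$,
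$$
\fm_J(f,\lambda)\le\sum_i\fm_J\Big(f_{A_i},\frac\lambda6\Big)+\frac{C_K}{\lambda^6}\Big(|J|+\min\Big\{\lambda\eta,\ \frac1{n_0}+\frac{n_0^4\,\mathcal E(S)}{\lambda^6}\Big\}\Big).
$$
\end{lem}

\begin{proof}
Cover $S$ by at most $K+1$ disjoint intervals $A_i$, each of mass at most $2/K$. Put $\mu=\lambda/(2K+2)$. At a point where $|f|>\lambda$, call $A_i$ \emph{significant} if $|f_{A_i}|>\mu$. If at most three intervals are significant, then one of them has $|f_{A_i}|>\lambda/6$. Otherwise let $A$ be a shortest significant interval. Two others lie on the same side of $A$, and the farther one, $B$, satisfies $d:=\dist(A,B)\ge\diam A$.

It remains to estimate $U=\{|f_A|>\mu,\ |f_B|>\mu\}$ for such a pair. By reflection, we may assume that $A$ lies to the left of $B$. Let $\xi=\max A$, and use the coordinates $s=d^2t$, $y=d(x-2\xi t)$ on $\R^2$. Up to a common phase, the frequencies are now $(-\zeta^2,\zeta)$ with $\zeta=(k-\xi)/d$. We have $\zeta\in[-1,0]$ on $A$ and $\zeta\ge1$ on $B$. Thus the chords of these two arcs are uniformly transversal.

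Cut $A$ and $B$ into $n=O(1+\lambda^2/C_2)$ intervals $\sigma$ of mass at most $C_2\lambda^{-2}$, where $C_2$ is large in terms of $K$. Let $g=\sum|f_\sigma|^2$, and let $G$ be $g$ minus its mean. Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on the unit disc and with Fourier support in the unit disc. For a disc $D$ of radius $r$ in the $(s,y)$ plane, let $\psi_D$ be the rescaled function, and put $\langle g\rangle_D=|D|^{-1}\int|\psi_D|^2g$.

\underline{\textbf{Large discs.}} Let $r\ge r_0:=d^2|J|$. A pair $k\ne k'$ in one $\sigma$ contributes to $\langle g\rangle_D$ only if $|k-k'|\,|k+k'-2\xi|\le2/|J|$. Since $k$ and $k'$ lie on the same side of $\xi$, there are $O(|J|^{-2})$ such pairs. As $\eta\le|J|$, we get $\langle g\rangle_D\le C_3$ for an absolute constant $C_3$. We take $C_3\ge2\langle1\rangle_D$.

\underline{\textbf{Discs with $\langle g\rangle_D\le C_3$.}} Call $\sigma$ \emph{short} if its arc has diameter at most $1/r$. For short $\sigma$, Bernstein's inequality gives $\sup_D|f_\sigma|^2\lesssim\langle|f_\sigma|^2\rangle_D$. Hence the short intervals contribute at most $C(nC_3)^{1/2}\le\mu/2$ to $f_A$ and to $f_B$ on $D$.

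Let $F_A$ and $F_B$ be $\psi_D$ times the remaining parts of $f_A$ and $f_B$. The $1/r$-neighborhoods of the remaining arcs have bounded overlap, so $\|F_A\|_{L^2}^2+\|F_B\|_{L^2}^2\lesssim|D|$. By transversality, the Fourier support of $F_A$ meets each translate of the reflected Fourier support of $F_B$ in measure $O(r^{-2})$. The Cauchy--Schwarz inequality gives
$$
\|F_AF_B\|_{L^2}^2\lesssim r^{-2}\|F_A\|_{L^2}^2\|F_B\|_{L^2}^2\lesssim|D|.
$$
Therefore $|U\cap D|\lesssim\mu^{-4}|D|$.

\underline{\textbf{Covering.}} Let $z\in U$. For very small discs centered at $z$, all intervals are short, and so $\langle g\rangle_D>C_3$. Let $D_z$ be the largest disc of dyadic radius centered at $z$ with this property. Its radius is less than $r_0$. Moreover, $\langle|G|\rangle_{D_z}\gtrsim1$, and the previous step applies to $4D_z$.

Let $z\in J\times[0,X]$ with $X$ very large, and put $w=\chi_J(t)(1+|x|/X)^{-2}$. The rapid decay of $\psi$ gives $\mathcal M(wG)\gtrsim1$ on $D_z$, where $\mathcal M$ is the Hardy--Littlewood maximal operator in $(s,y)$. By Vitali's lemma,
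\begin{equation}\label{Vitali}
|U\cap(J\times[0,X])|\lesssim\mu^{-4}\big|\{\mathcal M(wG)\ge c\}\big| .
\end{equation}

Write $G=\sum_{\nu\ne0}G_\nu(t)e^{i\nu x}$. Up to a unimodular factor, $G_\nu=\sum_kc_{k,\nu}e^{-2i\nu kt}$. Here $|c_{k,\nu}|\le|\widehat f(k)\widehat f(k+\nu)|$, and $c_{k,\nu}=0$ unless $k$ and $k+\nu$ lie in the same $\sigma$. Parseval's identity on each period gives
$$
\int\chi_J|G_\nu|^2dt\lesssim\Big(|J|+\frac1{|\nu|}\Big)\sum_k|c_{k,\nu}|^2 .
$$
We have $\sum_{k,\nu}|c_{k,\nu}|^2\lesssim_K\lambda^{-2}$. By the Cauchy--Schwarz inequality in $\nu$, we also have $\sum_{k,\nu}|c_{k,\nu}|^2/|\nu|\lesssim_K\eta/\lambda$. The $L^2$ maximal theorem in \eqref{Vitali}, followed by division by $X$, gives the first bound in the minimum.

For the second bound, use the $L^2$ maximal theorem for the part $|\nu|>n_0$. For the part $|\nu|\le n_0$, use the $L^4$ maximal theorem and $\int\chi_J|G_\nu|^4dt\lesssim\eta^8\mathcal E(S)$.
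\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_lin}]
Fix a finite bound on the frequencies. Let $\mathcal K$ be the best constant in
$$
\fm_J(f,\lambda)\le\mathcal K\lambda^{-6}m^2(m|J|+\lambda\eta),\qquad\|f\|_2^2\le m,
$$
over all such $f$, $m$, $\eta$, $\lambda$ and $|J|\le1$. It is finite. To bound it, normalize $m=1$ and assume $\lambda\ge2C_K$, since otherwise the inequality is trivial.

The coefficients larger than $2/\lambda$ contribute at most $\lambda/2$ to $|f|$, so we remove them. We enlarge $J$, if necessary, so that $|J|\ge\min(\eta,2/\lambda)$. Lemma \ref{lem_step}, at level $\lambda/2$, then gives $\mathcal K\le C\mathcal K/K+C_K'$. For large $K$, this proves (i). Part (ii) follows by summing (i) over dyadic $\lambda\ge1$.

For (iii), let $s_\lambda=\lambda^6\fm_J(f,\lambda)$ for dyadic $\lambda\ge1$. For dyadic $\nu$, let $f^\nu$ be the part of $f$ with coefficients in $(1/\nu,2/\nu]$, and let $m_\nu$ be its mass. The parts with $\nu\le\lambda/4$ sum to at most $\lambda/4$. We apply (i) at level $\lambda/4$ to the sum of the parts with $\nu\ge\lambda/|J|$. To each remaining part, we apply the inequality above at level $c(\lambda/\nu)^{1/12}\lambda$. The result is
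$$
s_\lambda\lesssim|J|+\beta_\lambda,\qquad\beta_\lambda=\sum_{\nu>\lambda/4}(\lambda/\nu)^{1/2}m_\nu^2,\qquad\sum_\lambda\beta_\lambda^{1/2}\lesssim1 .
$$
Since $|f|\le(\#S)^{1/2}$, we obtain
\begin{equation}\label{refined}
s_\lambda\lesssim1,\qquad\int_J|f|^6\lesssim|J|\log(2+\#S)+\sup_\lambda s_\lambda^{1/2},
\end{equation}
which proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_inv}]
Suppose that the statement fails for some $\epsilon$ along a sequence with $\delta\to0$. Implicit constants may depend on the sequence but not on its index.

\underline{\textbf{Reduction to one level.}} By \eqref{refined}, there is $\lambda$ with $s_\lambda\gtrsim1$. Put $N=\lambda^2$. Then $N\gtrsim|J|^{-1/3}\to\infty$. Let $S'$ be the set of $k$ with $c/\lambda\le|\widehat f(k)|\le8/\lambda$, where $c$ is a small constant. Thus $\#S'\lesssim N$.

Divide $\Z$ into intervals of length $HN$, where $H\to\infty$ slowly. At most $O(H)$ of them contain $N/H$ points of $S'$. By assumption, these intervals contribute $O(H^{3/2}\delta\lambda)=o(\lambda)$ to $f$ on $J\times\T$. We delete them from $f$ and from $S'$. Now
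\begin{equation}\label{sparse}
\mbox{every interval of length $O(N)$ contains $o(N)$ points of $S'$.}
\end{equation}
The larger coefficients contribute at most $\lambda/8$, and the smaller ones are controlled by Proposition \ref{prop_lin}(i). Hence $\fm_J(f_{S'},\lambda/2)\gtrsim N^{-3}$. We enlarge $J$ so that $|J|\ge8/\lambda$. We still have $|J|\to0$.

\underline{\textbf{Reduction to a progression.}} For any $\delta'>0$, repeated use of Theorem \ref{thm_Freiman}(i) splits $S'$ into a set $S_0$ with $\mathcal E(S_0)\le\delta'N^3$ and boundedly many subsets of progressions of bounded rank and size $O(N)$. By Lemma \ref{lem_step} and \eqref{refined},
$$
N^3\fm_J(f_{S_0},\lambda/4)\lesssim K^{-2}+C_K\big(|J|+n_0^{-1}+n_0^4\delta'\big).
$$
This is as small as we wish for suitable $K$, $n_0$ and $\delta'$. So there are $c'>0$ and a set $S''\subset S'$, contained in a progression
$$
P=\Big\{x_0+\sum_{i\le r}n_id_i:0\le n_i<N_i\Big\},\qquad\#P=O(N),
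$$
such that $U=\{|f_{S''}|>c'\lambda\}\cap(J\times\T)$ has measure $\gtrsim N^{-3}$. In particular, $\#S''\gtrsim N$.

Among all such choices along subsequences, take one with $r$ minimal. Then every $N_i$ tends to infinity, since otherwise we could split $P$ into boundedly many progressions of lower rank. By Theorem \ref{thm_Freiman}(ii), for each fixed integer $C$, the progression with sides $CN_i$ is eventually proper.

\underline{\textbf{Counting.}} Let $D_P(t,x)=\sum_{k\in P}e^{i(kx-k^2t)}$. Integrating $|f_{S''}|$ over $U$ and using the Cauchy--Schwarz inequality, we get
$$
N|U|^2\lesssim\int_U\int_U|D_P(z-z')|\,dz\,dz'.
$$
Hence $|D_P|\gtrsim N$ on a subset of $\{|t|\le|J|\}$ of measure $\gtrsim N^{-3}$. By Parseval's identity, each time slice of this set has measure $O(1/N)$. So its projection $\mathcal T$ to the time axis has measure $\gtrsim N^{-2}$.

By Theorem \ref{thm_Weyl}, there is $q=O(1)$ such that $\dist(qtd_id_j,2\pi\Z)\lesssim1/(N_iN_j)$ for all $t\in\mathcal T$. Thus $\cos(t\xi)\ge1/2$ on $\mathcal T$ whenever
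$$
\xi=q\sum_{i,j}m_{ij}d_id_j+\omega,\qquad|m_{ij}|\le c''N_iN_j,\quad|\omega|\le c''/|J|,
$$
with integers $m_{ij}$ and $\omega$. By Parseval's identity in $t$, there are $O(N^2)$ such values $\xi$. The set
$$
F=\Big\{\sum_{i,j}m_{ij}d_id_j+\omega:|m_{ij}|\le3N_iN_j,\ |\omega|\le1/|J|\Big\}
$$
is covered by boundedly many translates of these values, so $\#F\lesssim N^2$.

Let $P_0=P-x_0$ and $D=\diam P$. Let $d=\sum m_id_i$, with $|m_i|<N_i$, be the least positive element of $P-P$. Put $R=\min_iN_i/|m_i|$, so that $1<R\lesssim N$. With intervals understood as sets of integers,
$$
F\supset DP_0+dP_0+d^2[0,R^2]+[0,1/|J|].
$$
The points of $DP_0$ are at least $dD$ apart. Therefore, every set $Y$ with $DP_0+Y\subset F$ and $\diam Y\le2dD$ has $O(N)$ elements.

Taking $Y=dP_0+[0,\min(1/|J|,d^2-1)]$ shows that $d=O(1)$. Next take
$$
Y=d\big(P_0+d[0,R']\big),\qquad R'=\min\Big\{\max\Big(R^2,\frac1{d^2|J|}\Big),\frac Dd\Big\}.
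$$
For each fixed $C$, the translates $P_0+jd\lceil R\rceil$, $0\le j\le C$, are eventually disjoint, by the properness noted above. Since $\#Y\lesssim N$, it follows that $R'\lesssim R$. On the other hand,
$$
\frac1R\max\Big(R^2,\frac1{d^2|J|}\Big)\ge\frac1{d|J|^{1/2}}\to\infty.
$$
Hence $D\lesssim R\lesssim N$. So $S''$ lies in an interval of length $O(N)$, which contradicts \eqref{sparse}.
\end{proof}

\end{document}
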